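\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\fie}{\Bbbk}
\newcommand{\charf}{\mathrm{char}\,\fie}
\newcommand{\toba}{\mathfrak{B}}
\newcommand{\trid}{\triangleright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\SG}[1]{\mathbb{S}_{#1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[A Brauer construction for Nichols algebras]{A Brauer construction for
Nichols algebras and classes of involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
To a Nichols algebra over a finite group and a homogeneous generator of square
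zero we attach a braided Hopf algebra over a centralizer. The construction works
over every field. We use it to classify, in all characteristics other than two,
the finite-dimensional Nichols algebras with generators of square zero over
conjugacy classes of involutions which contain a commuting pair. Only the
transpositions of $\SG4$ and $\SG5$ occur. No further hypothesis on the relations
is made, and the classification of finite simple groups is not used.
\end{abstract}

\section*{Introduction}

The classification of finite-dimensional pointed Hopf algebras rests on knowing
which Yetter-Drinfeld modules over a group have a finite-dimensional Nichols
algebra. For connected sums of at least two simple modules over non-abelian
groups, Heckenberger and Vendramin gave the answer over every field
\cite{HV1,HV2}. For a single simple module there is no reflection theory to work
with. Heckenberger, Lochmann and Vendramin \cite{HLV1} treated braided racks over
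arbitrary fields, assuming that the Nichols algebra has many cubic relations.
They later conjectured that the known examples are the only ones
\cite[Conjecture 1.1]{HLV2}.

In characteristic zero much has been achieved since. Modules of prime dimension
were classified in \cite{HMV} and modules over solvable groups in \cite{AHV}.
Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin \cite{six}
proved that the Nichols algebras of the transpositions of $\SG n$, $n\ge6$, are
infinite-dimensional, and hence so are the Fomin-Kirillov algebras \cite{FK}. The
latter statement was also obtained by Zhang \cite{Z}. The papers
\cite{HMV,AHV,six} reduce the problem modulo a well-chosen prime $p$ and then use
an element of order $p$ of the group. Over a field of positive characteristic
there is no prime to choose.

In this paper the element of order $p$ is replaced by a generator $x$ of the
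Nichols algebra $B$ with $x^2=0$. We show that
\[
B_x=\{b\in B\mid xb\in Bx\}/(xB+Bx)
\]
is a braided Hopf algebra over the centralizer of the degree of $x$, whatever the
characteristic is. Most generators of $B$ disappear in $B_x$, and subracks give
rise to new primitive elements. The existence of most of these is deduced from
Poincar\'e duality alone. So we never need to know the Nichols algebras of the
subracks, which in positive characteristic are unknown even for dihedral racks.

Our main application is Theorem~\ref{thm:main}. Let $\charf\ne2$, let $G$ be a
finite group generated by a class $X$ of involutions two of which commute, and
let $V$ be a Yetter-Drinfeld module with support $X$ whose homogeneous elements
have square zero in $\toba(V)$. Then $\toba(V)$ is finite-dimensional only for
the four known modules over $\SG4$ and $\SG5$. The hypothesis on $X$ holds for
every generating class of involutions of a non-solvable group. In particular, the
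Nichols algebras of the Fomin-Kirillov modules of $\SG n$, $n\ge6$, remain
infinite-dimensional in every odd characteristic.

The strategy of applying a monoidal functor which kills generators, and then
feeding the new primitive elements into \cite{HV1,HV2}, comes from \cite{six},
where the functor is a semisimplification in characteristic $p$. Our functor is
the homology of an operator of square zero, as in the work of Duflo and Serganova
on Lie superalgebras \cite{DS}. The product on $B_x$ is the one known from
Hamiltonian reduction, and $B_x$ is an analog of the Brauer quotient of modular
representation theory.

We do not prove the conjecture of \cite{HLV2}. Even for classes of involutions,
three cases are left aside: characteristic two, generators of non-zero square,
and classes without a commuting pair. Remark~\ref{rem:limit} explains why the
method gives no obstruction in the last case.

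Section~\ref{sec:pre} fixes the notation and quotes the results we need. The Hopf
algebra $B_x$ is constructed in Section~\ref{sec:red}. Section~\ref{sec:inv}
contains the statement of the main theorem and some first restrictions on $X$. In
Section~\ref{sec:prim} we find primitive elements of $B_x$, and in
Section~\ref{sec:pairs} we use them to bound the number of dihedral subracks
through a point. The few remaining configurations are examined in
Section~\ref{sec:proof}.

\section{Racks and Nichols algebras}
\label{sec:pre}

\subsection{Notation}

Let $\fie$ be a field and $G$ a finite group. We write $g\trid h=ghg^{-1}$. A
\emph{subrack} of $G$ is a non-empty subset closed under $\trid$. As in
\cite{HLV1}, the racks of transpositions of $\SG4$ and $\SG5$ are denoted by
$\mathcal A$ and $\mathcal C$.

Let $V=\oplus_{g\in G}V_g$ be a finite-dimensional Yetter-Drinfeld module over
$G$. Its braiding is $c(v\otimes w)=g\cdot w\otimes v$ for $v\in V_g$. For
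$Z\subseteq G$ let $V_Z=\oplus_{g\in Z}V_g$. The Nichols algebra
$\toba(V)=\oplus_n\toba_n(V)$ is graded by $\mathbb N_0$ and by $G$. We speak of
the \emph{degree} and the \emph{$G$-degree}, respectively. For $n\ge1$ the
component
\begin{equation}\label{eq:delta}
\Delta_{1,n-1}(v_1\cdots v_n)=\sum_{i=1}^n(g_1\cdots g_{i-1})\cdot v_i\otimes
v_1\cdots v_{i-1}v_{i+1}\cdots v_n,\qquad v_i\in V_{g_i},
\end{equation}
of the coproduct is injective on $\toba_n(V)$. If $V_g=\fie v_g$, let
$v_g^*$ be the homogeneous functional with $v_g^*(v_g)=1$. Then
$\partial_g=(\id\otimes v_g^*)\Delta$ satisfies
\begin{equation}\label{eq:der}
\partial_g(bb')=\partial_g(b)(g\cdot b')+b\,\partial_g(b').
\end{equation}

The following facts are standard, see \cite{HS2}.
\begin{itemize}
\item[(N1)] The primitive elements of a finite-dimensional connected graded
braided Hopf algebra have a finite-dimensional Nichols algebra.
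\item[(N2)] Let $F$ be a subgroup of $G$ and $W\subseteq V_F$ an $F$-stable graded
subspace. If $\dim\toba(V)<\infty$, then a direct sum of composition factors of
$W$, taken from one composition series over $F$, has a finite-dimensional Nichols
algebra.
\item[(N3)] If $\toba(V)$ is finite-dimensional of top degree $N$, then
$\dim\toba_N(V)=1$, and the multiplication
$\toba_i(V)\times\toba_{N-i}(V)\to\toba_N(V)$ is non-degenerate for all $i$.
\end{itemize}

\subsection{Decomposable modules}

The \emph{graph} of a tuple $(U_1,\dots,U_\theta)$ of Yetter-Drinfeld modules has
an edge between $i$ and $j$, $i\ne j$, if $c^2\ne\id$ on $U_i\otimes U_j$. There
is such an edge whenever the supports do not commute elementwise. We need only
the following coarse consequences of the classification of Heckenberger and
Vendramin, which holds in every characteristic.

\begin{theorem}\label{thm:HV}
Let $U_1,\dots,U_\theta$ be absolutely simple Yetter-Drinfeld modules over a
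non-abelian group which is generated by their supports. Assume that their graph
is connected and that $\dim\toba(U_1\oplus\dots\oplus U_\theta)<\infty$.
\begin{enumerate}
\item If $\theta=2$, then both modules have dimension at most $4$, and one of them
has dimension at most $2$. Moreover, $(\id-c^2)(U_1\otimes U_2)$ is simple.
\item If $\theta\ge3$, then the graph is a tree. At most one $U_i$ has dimension
greater than $2$, and if there is one, then $\theta=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite[Theorem 2.1, Table 1]{HV1} and \cite[Theorem 7.2]{HS1}. Part (2)
is read off from the list of skeletons of finite type in
\cite[Theorem 2.5]{HV2}.
\end{proof}

\begin{lemma}\label{lem:forest}
Let $\charf\ne2$ and let $W$ be of diagonal type with all $q_{ij}\in\{\pm1\}$.
Join $i\ne j$ if $q_{ij}q_{ji}=-1$. If $\dim\toba(W)<\infty$, then this graph has
no cycle and no vertex with more than three neighbors.
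\end{lemma}

\begin{proof}
If $q_{ii}=1$ for some $i$, then $p=\charf$ is positive. The Cartan entry $a_{ij}$
of an edge is $-1$ if $q_{ii}=-1$, and it is the even number $1-p$ if $q_{ii}=1$.
In both cases the reflection $\alpha_j\mapsto\alpha_j-a_{ij}\alpha_i$ changes
none of the numbers $q_{jj}$ and $q_{jk}q_{kj}$. So all points of the Cartan graph
of $W$ have the same Cartan matrix. The Cartan graph is finite \cite{HS2}, hence
this matrix is of finite type.
\end{proof}

\section{The reduction of a Nichols algebra at a generator}
\label{sec:red}

In this section $\fie$ is arbitrary and $B=\toba(V)$. We fix $g\in G$ and assume
that $V_g=\fie x\ne0$ and $g\cdot x=-x$. Then $x^2=0$ in $B$. Let $C=C_G(g)$, and
let $\chi$ be the character of $C$ with $a\cdot x=\chi(a)x$.

\subsection{The Hopf algebra $B_x$}

\begin{definition}
The \emph{reduction of $B$ at $x$} is
$B_x=\{b\in B\mid xb\in Bx\}/(xB+Bx)$.
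\end{definition}

The reduction inherits from $B$ both gradings and the action of $C$. Congruences
in the next lemma are taken modulo $xB+Bx$.

\begin{lemma}\label{lem:homotopy}
Let $b,b'\in B$ be $G$-homogeneous, and let $u$ be the $G$-degree of $b$.
\begin{enumerate}
\item If $xb=b'y$ with $y\in V_k$ and $k\ne g$, then $b\in xB+By$.
\item If $xb=b'x$, then $bx\in xB$. Moreover, $b\equiv0$ if $u\notin C$, and
$b\equiv\chi(u)\,g\cdot b$ if $u\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:der} we have
$g\cdot b+x\partial_g(b)=\partial_g(b')(g\cdot y)$. Now act by $g^{-1}$.

(2) Here \eqref{eq:der} gives $g\cdot b+x\partial_g(b)=b'-\partial_g(b')x$, so
$b'\equiv g\cdot b$. Multiplying by $x$ on the right we get $(g\cdot b)x\in xB$,
and hence $bx\in xB$. Next apply $\partial'=(x^*\otimes\id)\Delta$ to $xb=b'x$.
We may assume that $b'$ has $G$-degree $u'=gug^{-1}$. The result is
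\[
b-x\partial'(b)=\partial'(b')x+x^*(u'\cdot x)\,b'.
\]
The scalar $x^*(u'\cdot x)$ is $\chi(u)$ if $u\in C$, and it is $0$ otherwise.
\end{proof}

\begin{theorem}\label{thm:red}
The reduction $B_x$ is a connected graded Hopf algebra in the category of
Yetter-Drinfeld modules over $C$. Its product is induced by that of $B$. On the
component of $G$-degree $u\in C$ the element $g$ acts by $\chi(u)^{-1}$.
\end{theorem}

\begin{proof}
Let $H=B\#\fie G$, so that $\Delta(x)=x\otimes1+g\otimes x$ and $gx=-xg$. For a
left $H$-module $N$ let
\[
D(N)=\{n\in N\mid xn=0\}/xN.
\]
The map $[n]\otimes[n']\mapsto[n\otimes n']$ is a natural isomorphism
\begin{equation}\label{eq:Kun}
D(N)\otimes D(N')\to D(N\otimes N').
\end{equation}
To see this, write $N'$ as a sum of trivial and free modules over
$\fie[x]/(x^2)$. A trivial summand contributes $D(N)$. A free summand contributes
nothing, because $g$ is bijective on $N$. Thus $D$ is a monoidal functor.

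The left ideal $Hx$ is a coideal, so $M=H/Hx$ is a coalgebra in the category of
$H$-modules. Hence $D(M)$ is a coalgebra. We have $D(M)=I/J$, where
\[
I=\{h\in H\mid xh\in Hx\},\qquad J=xH+Hx.
\]
Since $H=\oplus_{a\in G}Ba$ and $Hx=\oplus_{a\in G}B(a\cdot x)a$,
Lemma~\ref{lem:homotopy} shows that
\[
I/J=\bigoplus_{a\in C}B_x\,a\qquad\text{and}\qquad Ix\subseteq xH.
\]
It follows that $I$ is a subalgebra of $H$, that $J$ is an ideal of $I$, and that
$I/J$ acts on every $D(N)$.

Let $h\in I$ and write $\Delta[h]=\sum_i[h_i]\otimes[h_i']$ with
$h_i,h_i'\in I$. Elements $n\in N$ and $n'\in N'$ killed by $x$ define module maps
$M\to N$ and $M\to N'$. By the naturality of \eqref{eq:Kun},
\[
[h(n\otimes n')]=\sum_i[h_in]\otimes[h_i'n'].
\]
Take $N=N'=M$ and apply this to the terms of $\Delta[k]$, where $k\in I$. We obtain
$\Delta[hk]=\Delta[h]\Delta[k]$. The counit is multiplicative as well. So $I/J$ is
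a graded bialgebra whose component of degree zero is $\fie C$, and therefore it is
a Hopf algebra.

The projection $M\to\fie G$ is a map of module coalgebras, and it induces the
projection $I/J\to\fie C$. Hence the algebra of right coinvariants of $I/J$ is
$B_x$, the coaction on it is given by the $G$-degree, and the adjoint action of
$C$ is the one inherited from $B$. This proves that $I/J=B_x\#\fie C$. The last
claim is Lemma~\ref{lem:homotopy}(2).
\end{proof}

\subsection{Subracks}

Let $Z$ be a subrack of $G$ containing $g$.

\begin{lemma}\label{lem:retract}
Deleting all monomials with a factor outside $V_Z$ induces an idempotent graded
coalgebra endomorphism $\pi_Z$ of $B_x$ with image $\toba(V_Z)_x$. We have
$\pi_Z\pi_{Z'}=\pi_{Z\cap Z'}$ and $a\pi_Za^{-1}=\pi_{a\trid Z}$ for all $a\in C$.
\end{lemma}

\begin{proof}
The tensors with a homogeneous factor outside $V_Z$ span a complement of
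$V_Z^{\otimes n}$ in $V^{\otimes n}$, and both summands are stable under the braid
group. The quantum symmetrizer and the components of the coproduct are sums of
braids. So the deletion defines a projection $\pi\colon B\to\toba(V_Z)$ which
respects product, coproduct and $G$-degree.

The map $ba\mapsto\pi(b)a$ is a coalgebra endomorphism of $H$. It commutes with
left multiplication by $x$ and by $g$, and it preserves $Hx$. By \eqref{eq:Kun} it
induces a coalgebra endomorphism of $D(M)$, hence of $B_x$. The remaining claims
are clear.
\end{proof}

\begin{lemma}\label{lem:top}
Assume that $Z$ generates a dihedral group of order $2|Z|$, where $|Z|\ge3$ is
odd, and that $Z$ is its set of reflections. Assume that $\toba(V_Z)$ is
finite-dimensional of top degree $N$. Then $N$ is even, and $\toba(V_Z)_x$ has top
degree $N-1$.
\end{lemma}

\begin{proof}
The top component of $\toba(V_Z)$ is a one-dimensional Yetter-Drinfeld module over
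a group with trivial center. So its $G$-degree is $1$, and $N$ is even. By (N3),
the component of degree $N-1$ and $G$-degree $g$ is spanned by one element $b$,
and both $xb$ and $bx$ span the top component. Thus $b$ defines a class in the
reduction, and all classes of degree $N$ vanish.

Since $x^2=0$, the element $b$ lies neither in $x\toba(V_Z)$ nor in
$\toba(V_Z)x$. These two graded subspaces therefore meet the homogeneous component
$\fie b$ in zero, and so does their sum.
\end{proof}

\section{Nichols algebras over classes of involutions}
\label{sec:inv}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Assume that $\charf\ne2$. Let $G$ be a finite group generated by a conjugacy class
$X$ of involutions which contains two distinct commuting elements. Let $V$ be a
finite-dimensional Yetter-Drinfeld module over $G$ with support $X$ such that each
$g\in X$ acts on $V_g$ by $-1$. The following are equivalent.
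\begin{enumerate}
\item $\toba(V)$ is finite-dimensional.
\item $\dim V_g=1$ for all $g\in X$, and the pair $(G,X)$ is isomorphic to $\SG4$
or $\SG5$ with the class of transpositions.
\end{enumerate}
\end{theorem}

Condition (2) leaves two modules for each of the two groups. Their Nichols
algebras have dimension $576$ and $8294400$, respectively, see
\cite[Appendix A]{HLV1}. So only the implication (1)$\Rightarrow$(2) has to be
proved. This is done in the rest of the paper.

\begin{corollary}
Let $\charf\ne2$, and let $G$ be a finite non-solvable group generated by a class
$X$ of involutions. Let $V$ have support $X$, and assume that each $g\in X$ acts
on $V_g$ by $-1$. If $\dim\toba(V)<\infty$, then $G\simeq\SG5$ and
$X\simeq\mathcal C$.
\end{corollary}

\begin{proof}
If no two elements of $X$ commute, then $[G,G]$ has odd order by Glauberman's
$Z^*$-theorem \cite{Gl}. Then $G$ is solvable by the Feit-Thompson theorem. So
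Theorem~\ref{thm:main} applies.
\end{proof}

\begin{example}
Theorem~\ref{thm:main} applies to the reflections of the Coxeter groups of types
$A_n$ with $n\ge5$, $D_n$ with $n\ge4$, $E_6$, $E_7$, $E_8$, $H_3$ and $H_4$. In
every characteristic other than two, their Nichols algebras with generators of
square zero are infinite-dimensional.
\end{example}

\subsection{First restrictions}

From now on we assume the hypotheses of Theorem~\ref{thm:main} and condition (1).
We may and do assume that $\fie$ is algebraically closed. We use (N2) without
further mention.

Two elements $g,h\in X$ are \emph{linked} if $gh$ has odd order greater than $1$.
If $g$ inverts a non-trivial cyclic subgroup $R$ of odd order, then $gR$ is a
subrack of $X$. We call it an \emph{odd dihedral subrack}, and a \emph{line} if
$|R|$ is prime. Two points lie on at most one line.

\begin{lemma}\label{lem:orders}
\begin{enumerate}
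\item For $g,h\in X$, the order of $gh$ is $2$, $4$ or odd.
\item No element $u\ne1$ of odd order is inverted by two distinct commuting
elements of $X$.
\item $X$ contains a line, and $\dim V_g=1$ for all $g\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\ord(gh)=2k$ with $k\ge3$, then $g$ and $h$ lie in two different classes
of $\langle g,h\rangle$, both of size $k$. This contradicts
Theorem~\ref{thm:HV}(1).

(2) Otherwise let $g,h$ be two such elements. Then $hu\in X$, and $g\,hu$ has
order $2\,\ord(u)$. This contradicts (1).

(3) If there were no line, $G$ would be a $2$-group by the Baer-Suzuki theorem. A
$2$-group generated by one conjugacy class is cyclic, but $|X|>1$. So there is a
line $L$. Over $\langle L\rangle$, the module $V_L$ is a sum of $\dim V_g$ simple
modules of dimension $|L|\ge3$. By Theorem~\ref{thm:HV}(1) there is only one.
\end{proof}

Write $V_g=\fie v_g$, let $\chi_g$ be the character of $C_G(g)$ on $V_g$, and let
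\[
Y(g)=\{h\in X\mid gh=hg,\ h\ne g\}.
\]

\begin{lemma}\label{lem:mono}
If $h\in Y(g)$, then $\chi_g(h)=\chi_h(g)$. Hence $c^2=\id$ on $V_g\otimes V_h$,
and $v_gv_h=\pm v_hv_g$.
\end{lemma}

\begin{proof}
Let $N_\pm(g)$ be the set of all $h\in Y(g)$ with
$\chi_g(h)=\pm1=-\chi_h(g)$. Then $h\in N_+(g)$ if and only if $g\in N_-(h)$. As
$G$ is transitive on $X$, we get $|N_+(g)|=|N_-(g)|$. Suppose that this number is
positive. Let $F$ be the group generated by $g$ and $N=N_+(g)\cup N_-(g)$.
Consider the tuple formed by $V_g$ and the modules $V_O$, where $O$ runs over the
$F$-orbits in $N$. It has at least three members, and $V_g$ is adjacent to all
others.

Suppose that $F$ is not abelian. By Theorem~\ref{thm:HV}(2), different orbits
commute. So some orbit contains a non-commuting pair, and it has at least three
elements. By the same theorem the orbits are $N_+(g)$ and $N_-(g)$, and only one
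of them has more than two elements. This is absurd.

So $F$ is abelian, and $|N|\le3$ by Lemma~\ref{lem:forest}. Thus
$N_+(g)=\{f(g)\}$ for a $G$-equivariant permutation $f$ of $X$, and
$f^2(g)\ne g$. The elements $f^i(g)$ have the same centralizer, so they commute.
They form a cycle of length at least three, contrary to Lemma~\ref{lem:forest}.
\end{proof}

\begin{lemma}\label{lem:link}
Let $Z$ be an odd dihedral subrack. If $w\in X\setminus Z$ is linked to no element
of $Z$, then $w$ centralizes $Z$. The graph on $X$ formed by the linked pairs is
connected.
\end{lemma}

\begin{proof}
Let $g\in Z$ and $F=\langle Z,w\rangle$. Let $A_1$ be generated by the conjugates
of $w$ under the rotations of $\langle Z\rangle$, and $A_2$ by its conjugates
under the reflections. For $v\in Z$ we have $(vw)^4=1$, so $v\trid w$ commutes
with $w$. Hence $[A_1,A_2]=1$, and $A=A_1A_2$ is normal in $F$.

The element $g$ interchanges $A_1$ and $A_2$. If $g\in A$, then $A_1=A_2$, so $A$
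is abelian and contains $Z$. This is impossible. Thus $g$ and $w$ lie in different
classes of $F$.

Suppose that $w$ does not centralize $Z$. By Theorem~\ref{thm:HV}(1), the class of
$w$ in $F$ has at most two elements and the class of $g$ has at most four. So $w$
commutes with the rotations. Then $w\trid Z$ is equal to $Z$ or disjoint from it,
and by size it is equal. On $Z$ the involution $w$ commutes with a cyclic regular
group of odd order, so it acts trivially. This contradiction proves the first
claim.

Let $\Omega$ be a connected component of the graph. It is a union of odd dihedral
subracks, so the elements outside $\Omega$ centralize it. The elements of $\Omega$
normalize it. Therefore $\Omega=X$.
\end{proof}

\section{Primitive elements of the reduction}
\label{sec:prim}

Fix $g\in X$. Let $x=v_g$, $C=C_G(g)$, $\chi=\chi_g$, $Y=Y(g)$ and $B=\toba(V)$.
Let $P$ be the space of primitive elements of $B_x$. By Theorem~\ref{thm:red} and
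(N1), $P$ is a Yetter-Drinfeld module over $C$ and $\dim\toba(P)<\infty$.

\subsection{Odd dihedral subracks}

Let $\cS=\cS(g)$ be the set of non-trivial cyclic subgroups of odd prime power
order which are inverted by $g$. The group $C$ acts on $\cS$ by conjugation.

\begin{prop}\label{prop:PS}
There are non-zero graded subspaces $P_S\subseteq P$, $S\in\cS$, with the
following properties.
\begin{enumerate}
\item Their sum is direct, their $G$-degrees lie in $\{1,g\}$, and
$a\cdot P_S=P_{a\trid S}$ for all $a\in C$.
\item If $|S|$ is prime, then $P_S$ has $G$-degree $g$, and every involution
$a\in C$ normalizing $S$ acts on $P_S$ by $\chi(a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S\in\cS$, and let $S'$ be its maximal subgroup. The $G$-degrees of
$\toba(V_{gS})_x$ lie in $C\cap\langle g,S\rangle=\{1,g\}$. The $G$-degree is $g$
exactly in the odd degrees.

Let $|S|$ be prime. Define $P_S$ as the space of primitive elements in the odd
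part of $\toba(V_{gS})_x$. The odd part is non-zero by Lemma~\ref{lem:top}, and
its elements of least degree are primitive. So $P_S\ne0$.

Let $|S|$ be composite. Define $P_S$ as the space of primitive elements of
$\toba(V_{gS})_x$ killed by $\pi_{gS'}$. If $0\ne\omega\in\toba(V_{gS'})$ and
$k\in gS\setminus gS'$, then $\partial_k(\omega v_k)=\omega$. Hence
$\toba(V_{gS})$ has larger top degree than $\toba(V_{gS'})$. By
Lemma~\ref{lem:top}, $\pi_{gS'}$ is not injective on $\toba(V_{gS})_x$. An element
of least degree in the kernel of a graded coalgebra map is primitive. So again
$P_S\ne0$.

In both cases $\pi_{gT}$, where $T\in\cS$, is the identity on $P_S$ if
$S\subseteq T$, and it kills $P_S$ otherwise. Given a relation $\sum z_S=0$ with
$z_S\in P_S$, apply $\pi_{gT}$ for a minimal $T$ with $z_T\ne0$. This shows that
the sum is direct. Equivariance follows from Lemma~\ref{lem:retract}.

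For (2), note that one of $a$ and $ag$ centralizes $\langle g,S\rangle$. Call it
$b$. It acts on $V_{gS}$ by the scalar $\chi(b)=\pm1$, and hence by the same scalar
in odd degrees. Finally, $g$ acts on $P_S$ by $\chi(g)=-1$ by
Theorem~\ref{thm:red}.
\end{proof}

\subsection{Commuting elements and products of order four}

Let $w\in X$ with $\ord(gw)=4$. Then $g$ and $w$ generate a subrack
$Q=\{g,h,w,w'\}$, where $h=w\trid g\in Y$ and $w'=g\trid w$. We call $Q$ a
\emph{square on} $(g,h)$.

\begin{prop}\label{prop:Ph}
For $h\in Y$ let $r(h)$ be the number of squares on $(g,h)$. There are subspaces
$P_h\subseteq P$ of $G$-degree $h$ with $a\cdot P_h=P_{a\trid h}$ for all
$a\in C$. The space $P_h$ is the direct sum of $V_h$ and a space of degree three
and dimension $r(h)$. The element $g$ acts on $P_h$ by $\chi(h)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:mono}, $v_h$ defines a class in $B_x$. It is non-zero, and it is
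primitive since it has degree one.

Let $Q=\{g,h,w,w'\}$ be a square. Put $y=v_w$, $y'=v_{w'}$,
$\alpha=\chi_w(w')$ and $\beta=\chi(h)$. We have $gh=ww'$, and $c^4$ acts on
$V_{\{g,h\}}\otimes V_{\{w,w'\}}$ by $\alpha\beta$. If $\alpha\beta=-1$, then
$\id-c^2$ is injective on this space. The component of $G$-degree $gw$ of its image
is then two-dimensional, whereas the centralizer of $gw$ in $\langle g,w\rangle$
is abelian. This contradicts Theorem~\ref{thm:HV}(1). So $\alpha=\beta$.

Since $x^2=y^2=0$, Equation~\eqref{eq:delta} gives
\[
\Delta_{1,3}(xyxy)=x\otimes yxy+\alpha\,y\otimes xyx,\qquad
\Delta_{1,3}(yxyx)=y\otimes xyx+\beta\,x\otimes yxy.
\]
Hence $xyxy=\beta\,yxyx$. So $yxy$ defines a class $z_Q\in\toba(V_Q)_x$ of
$G$-degree $h$.

The Hurwitz orbits of $(g,w)$ and of $(w,g)$ have four elements each. A quadratic
relation supported on such an orbit involves all four monomials. So any two
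monomials of the orbit are linearly independent in $B$. By \eqref{eq:der}, up to
non-zero factors in each term,
\[
\partial_{w'}(xyy')=xy,\quad \partial_{w'}(yy'x)=yv_h,\quad
\partial_{w'}(yxy)=0,\quad \partial_w(yxy)=v_hy+yx.
\]
Therefore $xyy'$, $yy'x$ and $yxy$ are linearly independent.

In degree two, the components of $\toba(V_Q)$ with $G$-degree in $C$ are spanned by
$xv_h$ and $yy'$. The independence just proved has two consequences. First,
$z_Q\ne0$. Second, $xyy'\notin\toba(V_Q)x$, so $\toba(V_Q)_x$ vanishes in degree
two. Hence $z_Q$ is primitive.

By Theorem~\ref{thm:red}, $g$ acts on $v_h$ and on $z_Q$ by $\chi(h)$. In
particular, the line $\fie z_Q$ does not change if $w$ is replaced by $w'$, and $C$
permutes these lines. The maps $\pi_Q$ show that the elements $z_Q$ are linearly
independent. Let $P_h$ be spanned by $v_h$ and the $z_Q$, where $Q$ runs over the
squares on $(g,h)$.
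\end{proof}

Let $E\subseteq C$ be an elementary abelian $2$-group containing $g$. Every
$E$-stable graded subspace of $P$ with support in $E$ has a basis of homogeneous
common eigenvectors of $E$. Lemma~\ref{lem:forest} applies to this basis. We call
two such eigenvectors \emph{adjacent} if $c^2=-1$ on their tensor product.

\begin{lemma}\label{lem:leaf}
Let $h\in Y$, and let $S\in\cS$ with $S'=h\trid S\ne S$. Then $P_S\oplus P_{S'}$
contains a homogeneous eigenvector $z$ of $\langle g,h\rangle$ such that
$c^2=-\id$ on $\fie z\otimes P_h$.
\end{lemma}

\begin{proof}
Let $0\ne z_0\in P_S$ be homogeneous. Its $G$-degree acts on $P_h$ by a sign
$\epsilon$. Take $z=z_0-\epsilon\,h\cdot z_0$.
\end{proof}

\begin{example}
Let $X=\mathcal A$, $g=(1\,2)$ and $h=(3\,4)$. The two lines through $g$ give two
primitive elements of degree three, which are interchanged by $h$. Together with
$v_h$ they span a braided vector space of Cartan type $A_2\times A_1$. Its Nichols
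algebra has top degree $1+3+4+3=11$, one less than that of $\toba(V)$.
\end{example}

\begin{remark}\label{rem:limit}
If $C=\langle g\rangle$, as for odd dihedral racks, then Theorem~\ref{thm:red} says
that $B_x$ is an ordinary Hopf superalgebra. In positive characteristic every
finite-dimensional super vector space has a finite-dimensional Nichols algebra. So
in this case the primitive elements of $B_x$ yield no obstruction.
\end{remark}

\section{Commuting pairs}
\label{sec:pairs}

Let $n=|\cS(g)|$. This number does not depend on $g$. For $h\in Y$ let $m$ be the
number of members of $\cS$ moved by $h$. It is even. By
Lemma~\ref{lem:orders}(2), $h$ centralizes every member of $\cS$ which it does not
move.

\begin{prop}\label{prop:moved}
We have $2\le m\le6$ and $r(h)\le2$. If $r(h)>0$, then $m=2$.
\end{prop}

\begin{proof}
Suppose that $m=0$. Then $h$ commutes with every $v$ linked to $g$. Such a $v$ is
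conjugate to $g$ in $C_G(h)$, so $h$ commutes with every element linked to $v$ as
well. By Lemma~\ref{lem:link}, $h$ is central, which is false.

Lemma~\ref{lem:leaf} provides $m/2$ independent eigenvectors. Each of them is
adjacent to all $1+r(h)$ members of an eigenbasis of $P_h$. Now apply
Lemma~\ref{lem:forest}.
\end{proof}

\begin{prop}\label{prop:fixed}
\begin{enumerate}
\item If $n$ is even, then $m=n$, and no two elements of $Y$ are linked.
\item If $n$ is odd, then $m=n-1$. The member of $\cS$ centralized by $h$ has order
$3$, and it is maximal among the cyclic subgroups of odd order inverted by $g$.
The set $Y$ is a disjoint union of lines of size $3$ which centralize each other.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the connected component of $g$ in the graph of linked pairs on $Y(h)$.
It contains $gS$ for every $S\in\cS$ centralized by $h$. Assume that $|U|>1$. Then
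$V_U$ is simple over the non-abelian group $\langle U,h\rangle$.

We use the reduction at $v_h$. Its primitive elements include $V_U$ and the sum
of the spaces $P_T$, $T\in\cS(h)$. By Proposition~\ref{prop:moved}, $g$ moves some
$T$. By Lemma~\ref{lem:leaf}, this sum has a composition factor over
$\langle U,h\rangle$ which is adjacent to $V_U$. Theorem~\ref{thm:HV}(1) gives
$|U|\le4$. Two different odd dihedral subracks with a common point cover at least
five points. Hence $U$ is a line of size $3$.

So $h$ centralizes at most one member of $\cS$, and by parity it centralizes one
if and only if $n$ is odd. This holds for all commuting pairs. The description of
$Y$ follows by exchanging $g$ and $h$ and using Lemma~\ref{lem:link}.

Finally, let $h$ centralize $S\in\cS$, and suppose that $S\subsetneq R$, where $R$
is cyclic of odd order and inverted by $g$. Then $h$ does not centralize $gR$. By
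Lemma~\ref{lem:link}, $h$ is linked to some $v\in gR$. The group
$\langle h,v\rangle$ normalizes $S$, and $h$ and $v$ are conjugate in it. But $v$
inverts $S$ and $h$ centralizes it, a contradiction.
\end{proof}

\begin{prop}\label{prop:four}
If $n$ is odd, then $n\le5$. If $n\ne2$, then no product of two elements of $X$
has order $4$.
\end{prop}

\begin{proof}
Let $n$ be odd, and let $M\subseteq Y$ be the line containing $h$. Then
$\langle M\rangle\simeq\SG3$. Suppose that $m=6$. By Lemma~\ref{lem:leaf}, the
$(-1)$-eigenspace of $c^2$ on $(\oplus_SP_S)\otimes V_h$ has dimension at least
three. On a simple $\SG3$-module the eigenspaces of a transposition have dimension
at most one. So at least three composition factors of $\oplus_SP_S$ over
$\langle M,g\rangle$ are adjacent to $V_M$. As $\dim V_M=3$, this contradicts
Theorem~\ref{thm:HV}(2). Thus $n\le5$.

Suppose that $n$ is odd and $r(h)>0$. Then the parts of degree three of the spaces
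$P_k$, $k\in M$, contain a simple module with support $M$. Together with $V_M$ it
violates Theorem~\ref{thm:HV}(1). If $n$ is even and $r(h)>0$, then $n=m=2$ by
Proposition~\ref{prop:moved}.
\end{proof}

\begin{prop}\label{prop:prime}
Let $n\ne2$. Then every odd dihedral subrack is a line of size at most $m+1$.
\end{prop}

\begin{proof}
Let $\cM(g,h)$ be the set of maximal cyclic subgroups of odd order which are
inverted by $g$ and not centralized by $h$. By Proposition~\ref{prop:fixed}, its
cardinality $t$ is the same for all commuting pairs, and $h$ centralizes no
non-trivial subgroup of a member of $\cM(g,h)$.

Let $R\in\cM(g,h)$ and $g\ne v\in gR$. Then $v$ does not commute with $h$, so it is
linked to $h$ by Proposition~\ref{prop:four}. Thus $hv$ lies in some
$R'\in\cM(h,g)$. If $hv'\in R'$ for another $v'\in gR$, then $vv'\in R\cap R'$ is
inverted by $g$ and by $h$. This contradicts Lemma~\ref{lem:orders}(2). Hence
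\begin{equation}\label{eq:t}
|R|\le t+1.
\end{equation}

A member of $\cM(g,h)$ is determined by its Sylow subgroups. These are among the
$m\le6$ subgroups moved by $h$, and each prime accounts for an even number of the
latter. If at most two primes occur, there are at most $3\cdot5-1=14$ candidates,
and if all $14$ are present they are not all maximal. If three primes occur, there
are $6$, $12$ and $8$ candidates with one, two and three prime divisors. The
inclusion graphs between consecutive layers are biregular, so $12$ chains cover
all candidates. In every case $t\le13$.

By \eqref{eq:t}, all members of $\cM(g,h)$ now have prime power order. So $t\le m$,
and \eqref{eq:t} gives $|R|\le m+1\le7$. In particular $|R|$ is prime.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}
\label{sec:proof}

By Section~\ref{sec:pairs} we have $2\le n\le6$. We show that $n=2$ forces
$X\simeq\mathcal A$, that $n=3$ forces $X\simeq\mathcal C$, and that the other
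values do not occur. In the first two cases $G$ is generated by involutions
satisfying the Coxeter relations of $\SG4$ or $\SG5$, and it maps onto that group
by its action on $X$. So $G$ is $\SG4$ or $\SG5$. Together with
Lemma~\ref{lem:orders}(3), this proves the theorem.

We use two observations. First, if each point lies on $e$ lines of size $\ell$,
then counting incidences shows that
\begin{equation}\label{eq:div}
\ell\ \text{ divides }\ e\,|X|.
\end{equation}
Second, let $E\subseteq C$ be an elementary abelian $2$-group containing $g$, and
let $O\subseteq\cS$ be an $E$-orbit of subgroups of prime order. By
Proposition~\ref{prop:PS}(2), the space $\oplus_{S\in O}P_S$ contains the tensor
product of $\chi$ with the permutation module $\fie O$. Combining this with
Proposition~\ref{prop:Ph} we obtain:
\begin{itemize}
\item[($*$)] Every character $\psi$ of $E$ occurring in $\fie O$ yields an
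eigenvector in $\oplus_{S\in O}P_S$. For $h\in Y\cap E$, it is adjacent to the
eigenvectors in $P_h$ if $\psi(h)=-1$.
\end{itemize}

\subsection{The case $n=2$}

The two members of $\cS$ are interchanged by every $h\in Y$. So they have the same
prime order $\ell$. Each point lies on exactly two lines, and the points linked to
it are those on these lines. Thus $X$ is the edge set of a simple $\ell$-regular
graph whose vertices are the lines. Therefore
\begin{equation}\label{eq:lower}
|X|\ge\ell(\ell+1)/2.
\end{equation}

Let $L$ be a line through $g$. By Lemma~\ref{lem:link}, every $h\in Y$ is linked to
some $v\in L\setminus\{g\}$, and then also to $g\trid v\ne v$. Conversely, the
second line through $v$ contains at most one element of $Y$, by
Proposition~\ref{prop:fixed}(1). Hence $|Y|\le(\ell-1)/2$.

Let $r=\sum_{h\in Y}r(h)$. Then
\[
|X|=1+|Y|+2r+2(\ell-1),
\]
and $r\le2|Y|$ by Proposition~\ref{prop:moved}. So $|X|\le1+9(\ell-1)/2$, and
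\eqref{eq:lower} gives $\ell\le7$. Thus $|Y|\le3$. Two non-commuting elements of
$Y$ would generate a subrack of $Y$ with four elements. Hence
$E=\langle g,Y\rangle$ is elementary abelian.

By ($*$) there is one eigenvector which is adjacent to an eigenbasis of
$\oplus_{h\in Y}P_h$. Lemma~\ref{lem:forest} gives $|Y|+r\le3$. Since $|Y|\ge1$, we
get $|X|\le2\ell+4$. Now \eqref{eq:lower} forces $\ell=3$.

Choose $h\in Y$ and $v\in L$ linked to $h$. Then $g,v,h$ are Coxeter generators of
a subgroup $\SG4$, so $X$ contains a copy of $\mathcal A$. This copy contains both
lines through each of its points. By Lemma~\ref{lem:link} it is all of $X$.

\subsection{The cases $n=3$ and $n=5$}

Here, and in the next case, any two non-commuting points lie on a line, by
Propositions~\ref{prop:four} and \ref{prop:prime}. For $h\in Y$ let $L_h$ be the
unique line through $g$ which is stable under $h$. It has size $3$ and is
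centralized by $h$.

Suppose that all $L_h$ are equal to one line $L$. Then $L$ centralizes $Y$, so
$Y(g')=Y$ for all $g'\in L$. Let $M\subseteq Y$ be a line, and let $v\ne g$ be a
point on a line through $g$ other than $L$. Then $v$ commutes with no point of
$L\cup M$. A line through $v$ meets $L\cup M$ at most once. So $v$ lies on at least
six lines, a contradiction.

If $h,h'\in Y$ commute, then $h'$ stabilizes $L_h$, so $L_h=L_{h'}$. If $Y$
contained two lines, all $L_h$ would therefore coincide. So $Y$ is a single line.
If two of its points had the same $L_h$, then so would the third. Hence the three
lines $L_h$ are distinct.

Let $n=5$. The two remaining lines through $g$ are interchanged by every
$h\in Y$. So they have the same size $\ell\in\{3,5\}$, and $|X|=8+2\ell$. For
$\ell=3$ we get $|X|=14$ with five lines of size $3$ through each point. For
$\ell=5$ we get $|X|=18$ with two lines of size $5$ through each point. Both
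contradict \eqref{eq:div}.

Let $n=3$. Then $|X|=10$ and all products have order at most $3$. So $X$ is an
indecomposable braided rack of degree two in which each element moves six points.
The only such rack is $\mathcal C$, see \cite[Section 4]{HLV1}.

\subsection{The cases $n=4$ and $n=6$}

No $h\in Y$ commutes with a point linked to $g$. Hence commuting is an equivalence
relation on $X$. Its classes have size $s=|Y|+1$. The involution $g$ moves every
class except its own, because $v$ and $g\trid v$ are linked whenever $v$ and $g$
are. So
\begin{equation}\label{eq:classes}
2s\ \text{ divides }\ |X|-s.
\end{equation}

Suppose that $s\ge3$. Let $h,h'\in Y$ be distinct and $E=\langle g,h,h'\rangle$.
Neither $h$ nor $h'$ has a fixed point on $\cS$. So, by ($*$), every $E$-orbit on
$\cS$ yields an eigenvector adjacent to both $v_h$ and $v_{h'}$. Two orbits would
give a cycle of length four. Hence $\langle h,h'\rangle$ is transitive on $\cS$.
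Therefore $n=4$, all lines have the same size $\ell\in\{3,5\}$, and
$|X|-s\in\{8,16\}$. By \eqref{eq:classes}, $s\ge4$.

Choose three elements of $Y$. They act on $\cS$ as the three double transpositions.
Each of them takes the value $-1$ on two of the three non-trivial characters of
the Klein four-group. By ($*$) we obtain a cycle of length six, contrary to
Lemma~\ref{lem:forest}.

So $s=2$ and $Y=\{h\}$. The element $h$ pairs the lines through $g$. Let
$\ell_1,\dots,\ell_{n/2}$ be the sizes of the lines in these pairs. They are odd
primes at most $n+1$, and $|X|=2+2\sum_i(\ell_i-1)$.

For $n=4$, the sizes $(3,3)$, $(3,5)$ and $(5,5)$ give $|X|=10$, $14$ and $18$.
Each contradicts \eqref{eq:div}.

Let $n=6$. Unless all $\ell_i$ are $3$, condition \eqref{eq:div} says that each
$\ell_i$ divides $\ell_1+\ell_2+\ell_3-2$. This fails for all other triples from
$\{3,5,7\}$. So $X$ is a class of $3$-transpositions with $14$ elements, divided
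into seven commuting pairs. Two intersecting lines in a class of
$3$-transpositions generate either $\mathcal A$ or a rack of nine pairwise
non-commuting elements, see \cite{As} or \cite[Section 4]{HLV1}. There is no room
for the latter in $X$. So any two lines through $g$ generate a copy of
$\mathcal A$. This copy contains $h$, and $h$ interchanges the two lines. That
cannot hold for every pair among six lines.

This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{AAHLRV}

\bibitem[AAHLRV]{six}
N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, S.~Lentner, C.~Reiher and
L.~Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional},
arXiv:2610.10144.

\bibitem[AHV]{AHV}
N.~Andruskiewitsch, I.~Heckenberger and L.~Vendramin, \emph{Pointed Hopf algebras
of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.

\bibitem[As]{As}
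M.~Aschbacher, \emph{3-transposition groups}, Cambridge Tracts in Mathematics 124,
Cambridge University Press, 1997.

\bibitem[DS]{DS}
M.~Duflo and V.~Serganova, \emph{On associated variety for Lie superalgebras},
arXiv:math/0507198.

\bibitem[FK]{FK}
S.~Fomin and A.~N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert
calculus}, Advances in geometry, Progr. Math. 172, Birkh\"auser, 1999, 147--182.

\bibitem[Gl]{Gl}
G.~Glauberman, \emph{Central elements in core-free groups}, J. Algebra 4 (1966),
403--420.

\bibitem[HLV1]{HLV1}
I.~Heckenberger, A.~Lochmann and L.~Vendramin, \emph{Braided racks, Hurwitz actions
and Nichols algebras with many cubic relations}, Transform. Groups 17 (2012),
157--194.

\bibitem[HLV2]{HLV2}
I.~Heckenberger, A.~Lochmann and L.~Vendramin, \emph{Nichols algebras with many
cubic relations}, Trans. Amer. Math. Soc. 367 (2015), 6315--6356.

\bibitem[HMV]{HMV}
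I.~Heckenberger, E.~Meir and L.~Vendramin, \emph{Finite-dimensional Nichols
algebras of simple Yetter--Drinfeld modules (over groups) of prime dimension},
Adv. Math. 444 (2024).

\bibitem[HS1]{HS1}
I.~Heckenberger and H.-J. Schneider, \emph{Root systems and Weyl groupoids for
Nichols algebras}, Proc. Lond. Math. Soc. 101 (2010), 623--654.

\bibitem[HS2]{HS2}
I.~Heckenberger and H.-J. Schneider, \emph{Hopf algebras and root systems},
Mathematical Surveys and Monographs 247, Amer. Math. Soc., 2020.

\bibitem[HV1]{HV1}
I.~Heckenberger and L.~Vendramin, \emph{The classification of Nichols algebras over
groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017),
1977--2017.

\bibitem[HV2]{HV2}
I.~Heckenberger and L.~Vendramin, \emph{A classification of Nichols algebras of
semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. 19
(2017), 299--356.

\bibitem[Z]{Z}
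Y.~Zhang, \emph{On the Fomin--Kirillov algebras}, arXiv:2610.20033.

\end{thebibliography}

\end{document}
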